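# Rigidity of Quantum Principal Bundles in Higher Rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_q$ be the $q$-deformation of a compact simple Lie group of rank at least two. We prove that every unitary tensor functor from $\operatorname{Rep}G_q$ to a C\*-tensor category with simple unit is fully faithful, or has finite image, or factors through a proper Levi subgroup. This is a structure theorem for quantum principal $G_q$-bundles, and it contains a quantum counterpart of Margulis' normal subgroup theorem. We also prove character rigidity for the quantum groups of Kac type that are monoidally equivalent to $G_q$, for $G$ with trivial centre.

## 1. Introduction

This paper determines how the associated vector bundles of a quantum principal bundle can degenerate. The structure group is the deformation $G_q$, $0<q<1$, of a compact connected simple Lie group $G$ of rank at least two.

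Đurđević [D] identified quantum principal bundles with tensor functors from the representations of the structure group to bimodules over the base algebra. We consider such functors with an arbitrary target. Our main result, Theorem 4.6, says that a unitary tensor functor $\tau$ from $\operatorname{Rep}G_q$ to a C\*-tensor category with simple unit is of exactly one of three types.

- **(I)** $\tau$ is fully faithful.
- **(II)** $\tau$ preserves quantum dimensions, and only finitely many irreducible objects occur in the objects $\tau(U)$.
- **(III)** $\tau$ factors through the restriction to a proper Levi subgroup.

The alternative between (I) and (II) corresponds to Margulis' theorem that a quotient of a higher rank lattice is finite or has central kernel [M]. It implies that the subfactor standard invariants defined by $G_q$ have only finite depth proper enlargements. It also implies that a Kac type quantum group monoidally equivalent to $G_q$ has only finite proper quantum subgroups. When $G$ has trivial centre, we further show that the only II$_1$ factor representation of its function algebra is the regular one. This applies to the quantum automorphism group of the Higman–Sims graph, whose structure is asked about in [BCV].

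The closest earlier result is due to Neshveyev and Yamashita [NY1, NY2]. They showed that a functor which gives every representation its *classical* dimension factors through the maximal torus. Here nothing is assumed about dimensions. We use their category of natural transformations, and Arano's property (T) for $\operatorname{Rep}G_q$ [A1, A2].

Two ideas come from Margulis' proof: playing amenability against property (T), and taking limits along a wall of the Weyl chamber. The classical models for (III) and for the statement about II$_1$ factors are the theorems of Nevo–Zimmer [NZ], Peterson [P] and Boutonnet–Houdayer [BH]. Those proofs use unipotent subgroups and flows on homogeneous spaces. In their place we use estimates coming from the braiding.

The paper is arranged as follows. Section 2 attaches a Hilbert space to a tensor functor. Section 3 contains the limit argument. Section 4 proves the main theorem, and Section 5 gives the applications.

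The assumption on the rank is necessary. Every pseudoreal object of dimension $q+q^{-1}$, in any C\*-tensor category, defines a dimension-preserving functor on $\operatorname{Rep}SU_q(2)$.

## 2. Structural Analysis of Tensor Functors

### 2.1. Conventions

Let $T\subset G$ be a maximal torus, $\alpha_i$ the simple roots, and $\rho$ the half-sum of the positive roots. Short roots satisfy $(\alpha,\alpha)=2$. The category $\mathcal C=\operatorname{Rep}G_q$ consists of the finite-dimensional unitary $U_q(\mathfrak g)$-modules whose weights are characters of $T$. The generator $K_i$ acts on weight $\mu$ by $q^{(\alpha_i,\mu)}$, and
$$\Delta E_i=E_i\otimes K_i+1\otimes E_i,\qquad E_i^*=F_iK_i .$$
Tensor categories are taken to be strict, with direct sums and subobjects. For the standard facts below see [NT, Ch. 2], where the opposite coproduct is used.

We regard a vector $e\in V$ as a map $\mathbb C\to V$. Sums over $e,f$ run through an orthonormal basis of weight vectors. The standard solutions of the conjugate equations are
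$$R_V=\sum_e q^{-(\rho,\operatorname{wt}e)}\,\bar e\otimes e,\qquad \bar R_V=\sum_e q^{(\rho,\operatorname{wt}e)}\,e\otimes\bar e .$$
Put $d(V)=\|R_V\|^2$ and $\phi_e=q^{-2(\rho,\operatorname{wt}e)}/d(V)$, so that $\sum_e\phi_e=1$.

The braiding $\sigma\colon U\otimes V\to V\otimes U$ has the following properties.

- **(B1)** For weight vectors, $\sigma(u\otimes e)$ equals $q^{-(\operatorname{wt}u,\operatorname{wt}e)}e\otimes u$ plus terms of biweight $(\operatorname{wt}e+\beta,\operatorname{wt}u-\beta)$ with $\beta>0$. The term with $\beta=\alpha_i$ is a nonzero multiple of $E_ie\otimes F_iu$.
- **(B2)** Put $\theta(\lambda)=(\lambda,\lambda+2\rho)$. If $U,V$ are irreducible with highest weights $\kappa,\lambda$, then $\sigma^*\sigma=q^{\theta(\kappa)+\theta(\lambda)-\theta(\nu)}$ on the isotypic component of highest weight $\nu$. For every such component, $\nu-\lambda$ is a weight of $U$.

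Let $L_j\subset G_q$ be the Levi subgroup obtained by omitting $\alpha_j$. Write $\mathcal C_j(U,V)$ for its intertwiners, that is, the maps commuting with $T$ and with $E_i,F_i$ for $i\ne j$. Then $\mathcal C_i\cap\mathcal C_j=\mathcal C$ for $i\ne j$.

We need two analytic results.

**Amenability** [NT, §2.7]. There is a state $\mathfrak m$ on $\ell^\infty(\hat G_q)$ with $(\mathrm{id}\otimes\mathfrak m)\Delta(y)=\mathfrak m(y)1$.

**Property (T)** [A1, A2]. Let $W$ be a self-conjugate object generating $\mathcal C$. Let $\Theta$ be a \*-representation of the fusion algebra which is admissible in the sense of [PV]. If $d(W)$ lies in the spectrum of $\Theta(W)$, then some $\xi\neq0$ satisfies $\Theta(U)\xi=d(U)\xi$ for all $U$. Arano treats simply connected $G$, and the property passes to the neutral part of a finite grading [PV, §5].

### 2.2. Extensions and Boundary Maps

An *extension* of $\mathcal C$ is a C\*-category $\mathcal M\supset\mathcal C$ with the same objects, together with \*-functors $X\mapsto1_V\otimes X$ and $X\mapsto X\otimes1_V$. These must extend the operations of $\mathcal C$ and make $\mathcal M$ a strict $\mathcal C$-bimodule category. We also require the exchange law
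$$(X\otimes1)(1\otimes Y)=(1\otimes Y)(X\otimes1)$$
whenever $X$ or $Y$ belongs to $\mathcal C$. If it holds for all $X,Y$, the extension is *monoidal*. Extensions are essentially the centrally pointed bimodule categories of [HY]. A unitary tensor functor $\tau$ gives the monoidal extension $\mathcal D(U,V)=\operatorname{Mor}(\tau U,\tau V)$.

Frobenius reciprocity holds in every extension. In particular, each $X\in\mathcal M(U,V)$ has the form $(x\otimes1_V)f$ with $x\in\mathcal M(U\otimes\bar V,\mathbb 1)$ and $f\in\mathcal C$, and similarly on the left. For $X\in\mathcal M(U,U)$ put
$$\operatorname{Tr}^\ell X=R_U^*(1\otimes X)R_U,\qquad \operatorname{Tr}^rX=\bar R_U^*(X\otimes1)\bar R_U .$$
If $\mathcal D(\mathbb 1,\mathbb 1)=\mathbb C$, all the spaces $\mathcal D(U,V)$ are finite-dimensional. In that case $\tau$ preserves dimensions exactly when $\operatorname{Tr}^\ell=\operatorname{Tr}^r$ on $\mathcal D$ [NT, §2.2].

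**Definition.** A *boundary map* on $\mathcal M$ is a family of linear maps $\Psi\colon\mathcal M(U,V)\to\operatorname{Hom}_T(U,V)$ which is positive, is the identity on $\mathcal C$, is bimodular for composition with $\mathcal C$, and commutes with tensoring by $1_V$ on either side.

A boundary map commutes with both traces. Hence
$$\Psi(\mathcal M)\subset\mathcal C\quad\Longrightarrow\quad\Psi\operatorname{Tr}^\ell=\Psi\operatorname{Tr}^r. \tag{2.1}$$
For the same reason $\Psi$ is faithful when $\mathcal M(\mathbb 1,\mathbb 1)=\mathbb C$: the equality $\Psi(X^*X)=0$ gives $(1\otimes X)R=0$, so $X=0$.

**Lemma 2.1.** *Let $\varphi$ be a state on $\mathcal M(\mathbb 1,\mathbb 1)$. Let $\mathcal M_0$ be a subextension on which $\varphi\operatorname{Tr}^\ell=\varphi\operatorname{Tr}^r$, for instance $\mathcal C$. Then $\mathcal M$ has a boundary map such that $\Psi(\mathcal M_0)\subset\mathcal C$ and $\operatorname{Tr}^\ell\Psi=\varphi\operatorname{Tr}^\ell$ on $\mathcal M_0$.*

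*Proof.* Define $\mathbb E\colon\mathcal M\to\mathcal C$ by requiring $\operatorname{Tr}^\ell(f\,\mathbb E X)=\varphi\operatorname{Tr}^\ell(fX)$ for $f\in\mathcal C$. Since the solutions $R$ are standard, $\operatorname{Tr}^\ell(fX)=\operatorname{Tr}^\ell(Xf)$. So $\mathbb E$ is a conditional expectation. Taking the left partial trace of $f$ first, we find $\mathbb E(1\otimes X)=1\otimes\mathbb EX$. On $\mathcal M_0$ we may use $\operatorname{Tr}^r$ instead, and there $\mathbb E(X\otimes1)=\mathbb EX\otimes1$ as well.

For $X\in\mathcal M(U,V)$, the family $\mathbb E(X\otimes1_Z)$ is bounded and natural in $Z\in\mathcal C$. It defines an element $y_X\in B(U,V)\otimes\ell^\infty(\hat G_q)$. Put $\Psi_0(X)=(\mathrm{id}\otimes\mathfrak m)y_X$. The element $y_{X\otimes1_W}$ is the $W$-component of $(\mathrm{id}\otimes\Delta)y_X$, so $\Psi_0(X\otimes1_W)=\Psi_0(X)\otimes1_W$. The average $\Psi(X)=\int_Tt\,\Psi_0(X)t^{-1}dt$ is therefore a boundary map. It equals $\mathbb E$ on $\mathcal M_0$. ∎

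### 2.3. Dilation of a Boundary Map

Fix $\mathcal M$ and $\Psi$. Let $\mathcal K_V$ be the Hilbert space spanned by symbols $X[s]$, where $X\in\mathcal M(S,V)$ and $s\in S$, with
$$\langle X[s],X'[s']\rangle=\langle\Psi(X'^*X)s,s'\rangle .$$
Composition defines a \*-functor $\Pi(X)\colon\mathcal K_U\to\mathcal K_V$. Put $\mathcal K=\mathcal K_{\mathbb 1}$ and $\Omega=1[1]$. The maps
$$X[s]\otimes e\mapsto(X\otimes1)[s\otimes e],\qquad e\otimes X[s]\mapsto(1\otimes X)[e\otimes s]$$
are isometries $\mathcal K_U\otimes V\to\mathcal K_{U\otimes V}$ and $V\otimes\mathcal K_U\to\mathcal K_{V\otimes U}$. They are onto by Frobenius reciprocity.

We identify $\mathcal K_V$ with $\mathcal K\otimes V$ by the first map. The second then gives unitaries $c_V\colon\mathcal K\otimes V\to V\otimes\mathcal K$, natural in $V\in\mathcal C$. The definitions give
$$c_{V\otimes W}=(1\otimes c_W)(c_V\otimes1),\qquad c_V(\Omega\otimes e)=e\otimes\Omega,$$
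$$\Pi(X\otimes1_V)=\Pi(X)\otimes1,\qquad\Pi(1_V\otimes X)=(\gamma_V\otimes\mathrm{id})\Pi(X),$$
where $\gamma_V(x)=c_V^*(1\otimes x)c_V$. Moreover $\Pi(f)=1\otimes f$ for $f\in\mathcal C$, and
$$\Psi(X)=(\Omega^*\otimes1)\Pi(X)(\Omega\otimes1).$$
The torus acts unitarily by $X[s]\mapsto X[ts]$, and the operators $\Pi(X)$ and $c_V$ are $T$-equivariant.

By the *entries* of $X$ we mean the operators $(1\otimes e^*)\Pi(X)(1\otimes f)$ on $\mathcal K$. Let $N$ be the von Neumann algebra generated by all entries. It is normalized by $T$ and is stable under the maps $\gamma_{e,f}(x)=(1\otimes e^*)\gamma_V(x)(1\otimes f)$.

Put $c(e,f)=(e^*\otimes1)c_V(1\otimes f)$. This operator shifts weights by $\operatorname{wt}f-\operatorname{wt}e$, and
$$c(e\otimes e',f\otimes f')=c(e',f')\,c(e,f).$$
Naturality with respect to $R_V$ gives $\sqrt{\phi_e}\,c(\bar f,\bar e)^*=\sqrt{\phi_f}\,c(f,e)$. So these operators span a unital \*-algebra $\mathcal A$. Since $\gamma_{e,f}(x)\Omega=c(f,e)^*x\Omega$, we have
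$$\sqrt{\phi_e\phi_f}\;\gamma_{\bar e,\bar f}(x)\Omega=\phi_f\,c(f,e)\,x\Omega. \tag{2.2}$$
In particular, the vectors $x\Omega$, with $x$ an entry of a given subextension, span an $\mathcal A$-invariant space.

**Lemma 2.2.** *If $\mathcal M$ is monoidal, then $\Omega$ is separating for $N$, and $N\cap\mathcal A'$ is central in $N$.*

*Proof.* Let $N_1$ be generated by the entries of the operators $c_V\Pi(X)c_U^*$. Identify $\mathcal K_{U\otimes U'}$ with $U\otimes\mathcal K\otimes U'$. Then $X\otimes1$ acts by such an operator on the first two factors, and $1\otimes Y$ acts by $\Pi(Y)$ on the last two. The exchange law gives $N_1\subset N'$. Both claims follow, because $\Omega$ is cyclic for $N_1$ and $N\subset(N_1\cup\mathcal A)''$. ∎

Finally, for $X\in\mathcal M(\mathbb 1,U)$ and $m\in\mathcal C(U\otimes V,V\otimes U')$ put
$$t_m(X)=d(V)^{-1}(R_V^*\otimes1)\bigl(1_{\bar V}\otimes m(X\otimes1_V)\bigr)R_V\in\mathcal M(\mathbb 1,U').$$
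This operation preserves every subextension, and $\|t_m(X)\|\le\|m\|\|X\|$. Write $\Pi(X)=\sum_lx_l\otimes u_l$ in a weight basis of $U$. Then
$$\Pi(t_mX)=\sum_{e,f,l}\sqrt{\phi_e\phi_f}\;\gamma_{\bar e,\bar f}(x_l)\otimes(e^*\otimes1)m(u_l\otimes f). \tag{2.3}$$

## 3. Limits Along a Fundamental Weight

Fix an index $j$. Let $\omega$ be a positive multiple of the $j$-th fundamental weight which is a character of $T$. Let $V_1$ be the irreducible module of highest weight $\omega$, with unit highest weight vector $v$. Let $V_n\subset V_1^{\otimes n}$ be the submodule generated by $v_n=v^{\otimes n}$.

Write $V_n^\beta$ for the subspace of weight $n\omega-\beta$, and call $\beta$ its *depth*. Its dimension is bounded by Kostant's partition function of $\beta$. Every nonzero depth that occurs involves $\alpha_j$, so it satisfies $(\omega,\beta)\ge1$.

In any unitary module, let $p_n$ be the projection onto the isotypic components of highest weights $n\omega+\mu$ with $(\omega,\mu)=0$.

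**Lemma 3.1.** *Fix $\beta$.*

(a) *For large $r$ and all $n\ge r$, each unit vector of $V_n^\beta$ lies within $O(q^r)$ of $v_{n-r}\otimes V_r^\beta$, uniformly in $n$.*

(b) *On unit vectors $e\in V_n^\beta$, the quantity $\sum_i\|E_ie\|$ is bounded uniformly in $n$. If $\beta\ne0$, it is also bounded away from zero.*

(c) *Let $U$ be irreducible, and let $p$ be the projection onto its weights orthogonal to $\omega$. For $u\in U$ and unit vectors $e_n\in V_n^\beta$,*
$$p_n(u\otimes e_n)-pu\otimes e_n\to0 .$$

*Proof.* Let $e\in V_n^\beta$. Let $z_\delta$ be the isotypic component of $v\otimes e$ of highest weight $(n+1)\omega-\delta$, where $0\le\delta\le\beta$. By (B1), $\sigma^{-1}(v\otimes e)=q^{(\omega,n\omega-\beta)}e\otimes v$. So (B2) gives
$$\sum_\delta q^{(\delta,\delta)-2((n+1)\omega+\rho,\delta)}\|z_\delta\|^2=q^{-2(\omega,\beta)}\|e\|^2 .$$
Each $\delta\neq0$ that occurs is a depth of $V_1$. Hence $\|v\otimes e-z_0\|=O(q^n)\|e\|$.

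The map $e\mapsto z_0$ is a contraction $V_n\to V_{n+1}$ commuting with all $E_i$. For large $n$ it is injective on $V_n^\beta$. As the dimensions are bounded, it is eventually bijective there. Its composite from $V_r^\beta$ to $V_n^\beta$ differs from $e\mapsto v_{n-r}\otimes e$ by $O(q^r)$, which proves (a). For a fixed large $r$, these composites and their inverses are uniformly bounded on all depths $\le\beta$. This reduces (b) to the single irreducible module $V_r$, where it is clear.

For (c), let $\kappa$ be the highest weight of $U$ and let $u$ be a weight vector. Let $z_\mu$ be the component of $u\otimes v_n$ of highest weight $n\omega+\mu$. It vanishes unless $\mu\ge\operatorname{wt}u$. By (B1) and (B2),
$$\sum_\mu q^{\theta(\kappa)-\theta(\mu)-2n(\omega,\mu-\operatorname{wt}u)}\|z_\mu\|^2=\|u\|^2 .$$
Thus $z_\mu\to0$ unless $(\omega,\mu)=(\omega,\operatorname{wt}u)$. This proves (c) for $\beta=0$.

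For the general case, fix any free ultrafilter. Let $V_\infty^\beta$ be the ultraproduct of the spaces $V_n^\beta$, and let $V_\infty$ be the algebraic direct sum of the $V_\infty^\beta$. By (b), the operators $E_i$ act on $V_\infty$, and their common kernel is $V_\infty^0$. The $K_i$ also act, and $K_j$ acts as zero. So $p\otimes1$ commutes with every $\Delta E_i$ on $U\otimes V_\infty$.

The self-adjoint operator $D=\lim p_n-p\otimes1$ therefore commutes with every $\Delta E_i$. It vanishes on $U\otimes V_\infty^0$, so its range is orthogonal to that space. Suppose $D\neq0$. Choose $z$ in its range with a nonzero component $z_\beta\in U\otimes V_\infty^\beta$, where $\beta$ has the least possible height. Then $\beta\ne0$, so $(1\otimes E_i)z_\beta\ne0$ for some $i$. But this vector is the component of $(\Delta E_i)z$ of depth $\beta-\alpha_i$, contrary to minimality. ∎

Return to the dilation of a boundary map. Let $T_j\subset T$ be the one-parameter group acting on weight $\mu$ by $e^{it(\omega,\mu)}$. Put
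$$\mathcal K^j=\{\zeta\in\mathcal K:\ \text{every vector of }\mathcal A\zeta\text{ is fixed by }T_j\},\qquad a=c(v,v).$$
The space $\mathcal K^j$ is closed and $\mathcal A$-invariant. The operator $a$ is a contraction commuting with $T$. Weak limits below are taken along a free ultrafilter.

**Lemma 3.2.** *Let $\zeta$ be fixed by $T_j$, and let $e_n,f_n\in V_n$ be unit vectors of fixed depths. Then the weak limit of $c(e_n,f_n)\zeta$ lies in $\mathcal K^j$.*

*Proof.* Let $\Lambda$ be the set of weak cluster points of the sequence $a^n\zeta$. It is bounded, its elements are fixed by $T_j$, and $a\Lambda=\Lambda$. Since $\|a^n\zeta\|$ converges, $(1-a^*a)^{1/2}a^n\zeta\to0$. So each $\xi\in\Lambda$ has $\|a\xi\|=\|\xi\|$, which means $c_{V_1}(\xi\otimes v)=v\otimes a\xi$.

Let $f$ be a weight vector in any module $U$. Naturality of $c$ with respect to $\sigma\colon U\otimes V_1\to V_1\otimes U$, together with (B1), gives
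$$c_{U\otimes V_1}(\xi\otimes f\otimes v)=\sum_eq^{(\omega,\operatorname{wt}e-\operatorname{wt}f)}\,e\otimes v\otimes c(e,f)a\xi .$$
The $e$-component of the left side is $c_{V_1}(c(e,f)\xi\otimes v)$. Hence
$$\|c(e,f)\xi\|=q^{(\omega,\operatorname{wt}e-\operatorname{wt}f)}\|c(e,f)a\xi\| .$$
If the exponent is nonzero, taking the supremum over $\Lambda$ shows that $c(e,f)\Lambda=0$. If it is zero, $c(e,f)$ commutes with $T_j$. Thus $\Lambda\subset\mathcal K^j$.

By Lemma 3.1(a), $c(e_n,f_n)=c(e_n',f_n')a^{n-r}+O(q^r)$ for bounded sequences $e_n',f_n'$ in the finite-dimensional space $V_r$. So the weak limit in question lies within $O(q^r)$ of $\mathcal A\Lambda\subset\mathcal K^j$. Now let $r\to\infty$. ∎

**Proposition 3.3.** *Let $\mathcal S\subset\mathcal M$ be a subextension with $\Psi(\mathcal S)\not\subset\mathcal C_j$. Then, for some $U'$, the weak closure of $\Pi(\mathcal S(\mathbb 1,U'))$ contains an operator $Y$ such that*

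(i) *every entry $y$ of $Y$ satisfies $y\Omega,\,y^*\Omega\in\mathcal K^j$;*

(ii) *the weight zero vector $(\Omega^*\otimes1)Y\Omega\in U'$ is not $G_q$-invariant.*

*Proof.* By Frobenius reciprocity there are an irreducible $U$, an element $X\in\mathcal S(\mathbb 1,U)$ and an index $i\ne j$ such that $\eta=\Psi(X)$ satisfies $E_i\eta\ne0$. On $U\otimes V_n$, let $r_n$ be $p_n$ minus the isotypic projection of highest weight $n\omega$. By Lemma 3.1(c),
$$\eta\otimes v_n=r_n(\eta\otimes v_n)+h_n+o(1),$$
where $h_n$ is a highest weight vector or zero. Apply $E_i$, which is uniformly bounded on this weight space. The left side becomes $E_i\eta\otimes v_n$, and $h_n$ is killed. Therefore
$$\liminf_n\|r_n(\eta\otimes v_n)\|>0. \tag{3.1}$$

Put $b_n=(\sigma^*)^{-1}r_n\colon U\otimes V_n\to V_n\otimes U$. These maps are uniformly bounded by (B2). Fix an integer $s$, to be chosen later. On $V_n\otimes V_s$, the operator $B_n=q^{2ns(\omega,\omega)}\sigma^*\sigma$ is a contraction by (B2). Define
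$$g_n=(B_n\otimes1)(1\otimes\bar R_{V_s}),\qquad \xi=q^{-s(\rho,\omega)}v_s\otimes\bar v_s .$$
By (B1), $(1\otimes\xi^*)g_n$ acts on $V_n^\beta$ as the scalar $q^{2s(\omega,\beta)}$. Set
$$U'=V_s\otimes\bar V_s\otimes U,\qquad m_n=(g_n\otimes1_U)b_n,\qquad Y_n=t_{m_n}(X).$$
The sequence $\Pi(Y_n)$ is bounded. Let $Y$ be its weak limit.

For $e\in V_n^\beta$ we have $\phi_e=q^{2(\rho,\beta)}\phi_{v_n}$. The series $\sum_\beta q^{2(\rho,\beta)}\dim V_n^\beta$ is dominated termwise by the expansion of $\prod_{\alpha>0}(1-q^{2(\rho,\alpha)})^{-1}$. So $\inf_n\phi_{v_n}>0$, and the unit vectors $d(V_n)^{-1/2}R_{V_n}$ are uniformly approximated by their truncations to finitely many depths.

To prove (i), we may therefore restrict the sum (2.3) to finitely many depths of $e$ and $f$. Since $m_n=m_np_n$, the terms with $(\omega,\operatorname{wt}u_l)\ne0$ tend to zero by Lemma 3.1(c). In the remaining terms $x_l$ commutes with $T_j$. For these, (i) follows from (2.2), Lemma 3.2 and the identity $\gamma_{\bar e,\bar f}(x)^*=\gamma_{\bar f,\bar e}(x^*)$.

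To prove (ii), note first that every intertwiner $U\otimes V_n\to V_n$ annihilates $r_n$. So the vector
$$\Psi(Y_n)=\sum_e\phi_e(e^*\otimes1)m_n(\eta\otimes e)$$
is orthogonal to all invariant vectors of $U'$. It remains to show that its limit is nonzero. Writing $\beta_e$ for the depth of $e$, we have
$$\langle\Psi(Y_n),\xi\otimes\eta\rangle=\sum_e\phi_e\,q^{2s(\omega,\beta_e)}\langle b_n(\eta\otimes e),e\otimes\eta\rangle .$$
Since $\sigma(\eta\otimes v_n)=v_n\otimes\eta$, the term $e=v_n$ equals $\phi_{v_n}\|r_n(\eta\otimes v_n)\|^2$. The sum of the other terms has modulus at most $q^{2s}\|b_n\|\|\eta\|^2$. By (3.1), the limit is nonzero once $s$ is large. ∎

## 4. Rigidity of Tensor Functors

### 4.1. Functors Preserving Dimensions

Let $\Psi$ be a boundary map on $\mathcal M$, and let $\mathcal M_0$ be a subextension with $\Psi(\mathcal M_0)\subset\mathcal C$. Let $\mathcal H\subset\mathcal K$ be the closed span of the vectors $x[s]$ with $x\in\mathcal M_0(S,\mathbb 1)$.

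Acting on $s$ makes $\mathcal H$ a unitary $G_q$-module. We write $\mathcal H^G$ for its invariant vectors. The construction of Section 2.3, applied to $\mathcal M_0$, shows that $c_V$ restricts to a $G_q$-equivariant unitary $\mathcal H\otimes V\to V\otimes\mathcal H$. The projection onto $\mathcal H$ commutes with $T$, with $\mathcal A$, and with the entries of $\mathcal M_0$.

The next lemma plays the part of the Howe–Moore theorem; compare [ALW].

**Lemma 4.1.** *If $\zeta\in\mathcal H\cap\mathcal K^j$, then $\|a^n\zeta\|=\|\zeta\|$ and $\operatorname{dist}(a^n\zeta,\mathcal H^G)\to0$.*

*Proof.* If $e\in V_n$ has nonzero depth, the vector $c(e,v_n)\zeta$ is fixed by $T_j$ and also has nonzero $T_j$-weight. So it vanishes, and $c_{V_n}(\zeta\otimes v_n)=v_n\otimes a^n\zeta$. By Lemma 3.1(c) and density, $\|p_n(\zeta\otimes v_n)\|\to\|\zeta\|$. Equivariance of $c_{V_n}$ now gives
$$\|p_n(v_n\otimes a^n\zeta)\|\to\|\zeta\|=\|a^n\zeta\| .$$

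Let $S$ be irreducible with highest weight $\kappa\ne0$, and let $s\in S$ be fixed by $T_j$. Then $v_n\otimes s=\sigma(s\otimes v_n)$. As $G$ is simple, $(\omega,\kappa)>0$. So a weight $\mu$ of $S$ orthogonal to $\omega$ differs from $\kappa$, and
$$\theta(\kappa)-\theta(\mu)\ge2(\rho,\kappa-\mu)\ge2 .$$
By (B2), $\|p_n(v_n\otimes s)\|\le q\|s\|$. Decomposing $\mathcal H$ into irreducibles, we obtain
$$\|p_n(v_n\otimes a^n\zeta)\|^2\le\|\zeta\|^2-(1-q^2)\operatorname{dist}(a^n\zeta,\mathcal H^G)^2 .$$
The claim follows. ∎

**Lemma 4.2.** *Let $S$ be a nontrivial irreducible module, and let $\eta\in U$ be a non-invariant vector of weight zero. Suppose that $f\in\mathcal C(S\otimes U,U\otimes S)$ satisfies $f(s\otimes\eta)=\lambda\,\eta\otimes s$ for all $s\in S$. Then $\lambda=0$.*

*Proof.* Choose $E=E_i$ with $E\eta\ne0$, and let $r\ge1$ be maximal with $E^r\eta\ne0$. Put $p=q^{(\alpha_i,\alpha_i)}$. The module $S$ contains a complete $\alpha_i$-string from a vector $s_-$ to $s_+=E^ms_-$, with $m\ge1$ and $K_is_\pm=p^{\pm m/2}s_\pm$. We use the formula
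$$(\Delta E)^n=\sum_k\binom nk_{\!p}\,E^k\otimes E^{n-k}K_i^k .$$
Applying $E^r$ to the hypothesis for $s_+$ gives
$$f(s_+\otimes E^r\eta)=\lambda p^{mr/2}E^r\eta\otimes s_+ .$$
Applying $E^{m+r}$ to the hypothesis for $s_-$, and cancelling the equal Gaussian binomials, gives the same identity with $p^{-mr/2}$. Hence $\lambda=0$. ∎

**Proposition 4.3.** *Suppose that $\mathcal H\cap\mathcal K^j=\mathbb C\Omega$ for all $j$, and that $\Psi(\mathcal M)\not\subset\mathcal C$. Let $S$ be a nontrivial irreducible module. Let $x_1,x_2\in\mathcal M_0(S,\mathbb 1)$ satisfy*
$$(X\otimes1_S)x_1^*=(1_U\otimes x_1^*)X,\qquad Xx_2=(x_2\otimes1_U)(1_S\otimes X) \tag{4.1}$$
*for all $U$ and all $X\in\mathcal M(\mathbb 1,U)$. Then $\Psi(x_1^*x_2)=0$.*

*Proof.* Since the rank is at least two, $\Psi(\mathcal M)\not\subset\mathcal C_j$ for some $j$. Take $Y\colon\mathcal K\to\mathcal K\otimes U$ from Proposition 3.3, and put $\eta=(\Omega^*\otimes1)Y\Omega$. Let $Z=(1_U\otimes x_1^*)(x_2\otimes1_U)$, a morphism of $\mathcal M_0$. By (4.1), $(X\otimes1)x_1^*x_2=Z(1\otimes X)$ for all $X$. Passing to the weak limit gives
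$$(Y\otimes1)\,\Pi(x_1^*x_2)=\Pi(Z)\,(\gamma_S\otimes\mathrm{id})(Y).$$

The projection onto $\mathcal H$ maps $\mathcal K^j$ into $\mathcal H\cap\mathcal K^j=\mathbb C\Omega$. So for every entry $y$ of $Y$, it sends $y\Omega$ and $y^*\Omega$ to multiples of $\Omega$.

Apply the displayed identity to $\Omega\otimes s$, and then apply $\Omega^*\otimes1$. On the left, $\Pi(x_1^*x_2)(\Omega\otimes s)$ lies in $\mathcal H\otimes S$, so we get $\eta\otimes\Psi(x_1^*x_2)s$. On the right, the vector $(c_S^*\otimes1)(s\otimes Y\Omega)$ projects onto $\Omega\otimes s\otimes\eta$, so we get $\Psi(Z)(s\otimes\eta)$. Here $\Psi(Z)\in\mathcal C$ and $\Psi(x_1^*x_2)$ is a scalar. By Lemma 4.2 this scalar is zero. ∎

**Theorem 4.4 (normal subgroup theorem).** *A dimension-preserving unitary tensor functor $\tau$ from $\mathcal C$ to a C\*-tensor category with simple unit is of type* (I) *or* (II).

*Proof.* Replace the target by the full subcategory of subobjects of the $\tau(U)$. It is rigid. Let $I$ be its set of classes of irreducible objects. We omit $\tau$ from the notation.

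Following [NY1], let $\mathcal M(U,V)$ consist of the bounded natural transformations $X_Z\colon U\otimes Z\to V\otimes Z$, with $Z$ in the target. Set
$$(1_V\otimes X)_Z=1_V\otimes X_Z,\qquad(X\otimes1_V)_Z=X_{V\otimes Z}.$$
This is a monoidal extension containing $\mathcal D$. Apply Lemma 2.1 with $\mathcal M_0=\mathcal D$ and any state.

Here $\mathcal H^G=\mathbb C\Omega$, and $a$ preserves $\Omega^\perp$. So Lemma 4.1 gives $\mathcal H\cap\mathcal K^j=\mathbb C\Omega$ for all $j$.

Suppose that $\Psi(\mathcal M)\not\subset\mathcal C$. Proposition 4.3 gives $\Psi(x^*x)=0$ for every $x\in\mathcal D(S,\mathbb 1)$ with $S$ nontrivial and irreducible. Hence $x=0$. By Frobenius reciprocity, $\tau$ is fully faithful.

Suppose now that $\Psi(\mathcal M)\subset\mathcal C$. Let $W$ be a self-conjugate generator of $\mathcal C$. Let $\Gamma$ be the symmetric matrix of tensoring by $W$ on $\ell^2(I)$. Its graph is connected, and $\|\Gamma\|\le d(W)$. We show that equality holds.

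For $\lambda>\|\Gamma\|$, the function $h=(\lambda-\Gamma)^{-1}\delta_{\mathbb 1}$ is strictly positive and satisfies $\Gamma h\le\lambda h$. Let $g$ be the natural endomorphism of the identity functor with $g_Z=h(Z)/d(Z)$ for $Z\in I$. Put
$$X_Z=g_{W\otimes Z}\,(1_W\otimes g_Z)^{-1}.$$
For neighbouring $Z,Z'$ we have $h(Z')\le\lambda h(Z)$ and $d(Z')\le d(W)d(Z)$. So $X$ is a positive invertible element of $\mathcal M(W,W)$. Since $\tau$ preserves standard solutions, for $Z\in I$ we have
$$(\operatorname{Tr}^\ell X)_Z=\sum_{Z'}\Gamma_{ZZ'}\frac{d(Z')g_{Z'}}{d(Z)g_Z}=\frac{(\Gamma h)(Z)}{h(Z)}\le\lambda .$$
Naturality of $g$ gives
$$(\operatorname{Tr}^rX^{-1})_Z=g_Z^{-1}(\bar R_W^*\otimes1)(1_W\otimes g_{\bar W\otimes Z})(\bar R_W\otimes1).$$
This is the same number, because $\bar W\cong W$. By (2.1),
$$2d(W)\le\Psi\operatorname{Tr}^\ell(X+X^{-1})=\Psi\operatorname{Tr}^\ell X+\Psi\operatorname{Tr}^rX^{-1}\le2\lambda .$$
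Thus $\|\Gamma\|=d(W)$. As $\Gamma$ has nonnegative entries, $d(W)$ lies in its spectrum.

The representation of the fusion algebra of $\mathcal C$ on $\ell^2(I)$ is admissible. Indeed, it is admissible for the target category, being its regular representation [PV, §4]. This means that its normalized diagonal coefficients define completely positive multiplier maps on the algebras $\mathcal D(U\otimes V,U\otimes V)$. Restrict these maps to $\mathcal C$ and compose with $\Psi$. Since $\Psi$ is bimodular, preserves traces and commutes with tensoring, we obtain the corresponding multiplier maps of $\mathcal C$. So these are completely positive too.

Property (T) now gives a nonzero $\xi\in\ell^2(I)$ with $\Gamma\xi=d(W)\xi$, and we may take $\xi$ real. The function $\xi/d$ is harmonic for the irreducible Markov chain with transition probabilities $\Gamma_{ZZ'}d(Z')/(d(W)d(Z))$. It vanishes at infinity, so by the maximum principle it is a nonzero constant. Hence $I$ is finite. ∎

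### 4.2. Reduction of the Structure Group

**Proposition 4.5.** *Let $\tau$ be a unitary tensor functor from $\mathcal C$ to a C\*-tensor category with simple unit. If $\tau$ does not preserve dimensions, it factors through $\operatorname{Rep}L_j$ for some $j$.*

*Proof.* The boundary maps on $\mathcal D$ form a compact convex set, nonempty by Lemma 2.1. Let $\Psi$ be an extreme point. By (2.1), $\Psi(\mathcal D)\not\subset\mathcal C$. The functor $\Pi$ is faithful, and $\Omega$ is separating for $N$ by Lemma 2.2.

*Step 1: we find a subextension $\mathcal S$ with $T$-invariant entries and $\Psi(\mathcal S)\not\subset\mathcal C$.*

Since $\Omega$ is separating, an element $x\in N$ has $x\Omega\in\mathcal K^j$ exactly when all $\gamma_V(x)$ commute with $T_j\otimes1$. Such elements form a \*-algebra $N^j$, stable under the maps $\gamma_{e,f}$. For a set $J$ of indices, the morphisms with entries in $\bigcap_{j\in J}N^j$ therefore form a subextension $\mathcal D^J$. Choose $J$ maximal with $\Psi(\mathcal D^J)\not\subset\mathcal C$, and put $\mathcal S=\mathcal D^J$. We claim that $J$ contains all indices.

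Morphism spaces are finite-dimensional, hence weakly closed. So Proposition 3.3 and maximality give $\Psi(\mathcal S)\subset\mathcal C_i$ for each $i\notin J$. Thus at most one index is missing.

Suppose that $i$ is missing. Let $x\in\mathcal S(S,\mathbb 1)$, and let $s$ be a weight vector with $x[s]\ne0$. This vector is fixed by $T_k$ for all $k\ne i$, so $\operatorname{wt}s\in\mathbb R\alpha_i$. Hence the range of $\Psi(x^*x)$ is an $L_i$-module whose weights lie in $\mathbb R\alpha_i$. These weights are permuted by the reflection in a simple root adjacent to $\alpha_i$, so they are all zero.

It follows that $y\Omega$ is fixed by $T$ for every entry $y$ of $\mathcal S$. These vectors span an $\mathcal A$-invariant space, so they lie in $\mathcal K^i$. Then $\mathcal D^{J\cup\{i\}}=\mathcal S$, contrary to maximality. This proves the claim.

*Step 2: we find $X\in\mathcal D(\mathbb 1,U)$ with $\Pi(X)=1\otimes\eta$ and $\eta$ non-invariant.*

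Start with any $X\in\mathcal S(\mathbb 1,U)$ for which $\eta=\Psi(X)$ is non-invariant. In $\Pi(X)=\sum x_l\otimes u_l$, only vectors $u_l$ of weight zero occur. Also $c(f,e)x_l\Omega=0$ unless $\operatorname{wt}e=\operatorname{wt}f$. Let $W$ generate $\mathcal C$, and take $m=\sigma\colon U\otimes W\to W\otimes U$. By (2.2), (2.3) and (B1),
$$\Pi(t_mX)\Omega=(b\otimes1)\Pi(X)\Omega,\qquad b=\sum_{e}\phi_e\,c(e,e),$$
where $e$ runs through the basis of $W$.

The operator $b$ is a contraction with $b^*\Omega=\Omega$. By the mean ergodic theorem and finite dimensionality, we may replace $X$ by the Cesàro limit of the $t_m^kX$. Then $\eta$ is unchanged, and every entry $x$ satisfies $bx\Omega=x\Omega$. Strict convexity gives $c(e,e)x\Omega=x\Omega$, so $c_W(x\Omega\otimes e)=e\otimes x\Omega$. The same then holds for every module $V$. Thus $\gamma_V(x)=x\otimes1$, and $x$ belongs to $N_0=N\cap\mathcal A'\cap T'$.

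By Lemma 2.2, $N_0$ is central in $N$. Suppose it contains a projection $z\ne0,1$. Compressing $\Pi$ by the normalizations of $z\Omega$ and $(1-z)\Omega$ gives two boundary maps, of which $\Psi$ is a proper convex combination. By extremality both equal $\Psi$. So $\langle y\Omega,z\Omega\rangle=\|z\Omega\|^2\langle y\Omega,\Omega\rangle$ for all entries $y$. This forces $z\Omega\in\mathbb C\Omega$, which is impossible. Hence $N_0=\mathbb C$, and $\Pi(X)=1\otimes\eta$.

*Step 3: we identify the Levi subgroup.*

Let $\mathcal E$ consist of the linear maps $g$ with $1\otimes g\in\Pi(\mathcal D)$. These maps are $T$-equivariant. They form a tensor \*-category containing $\mathcal C$ and $\eta$, and $g\mapsto\Pi^{-1}(1\otimes g)$ extends $\tau$ to it. Choose $j$ with $E_j\eta\ne0$. It suffices to show that $\mathcal C_j\subset\mathcal E$, since every $L_j$-module is a summand of a restricted $G_q$-module.

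Let $V'\subset V_n$ be the smallest subspace which contains $v_n$ and whose projection lies in $\mathcal E$. Consider an index $k$.

- If $E_k$ kills all vectors in the spaces $\mathcal E(\mathbb 1,U)$, then it commutes with $\mathcal E$ by Frobenius reciprocity. So it preserves $V'$.
- Otherwise some $\eta'\in\mathcal E(\mathbb 1,U)$ has $F_k\eta'\ne0$. The map $e\mapsto\sigma(\eta'\otimes e)-e\otimes\eta'$ lies in $\mathcal E$ and kills $v_n$, so it kills $V'$. By (B1), $E_kV'=0$.

Thus $V'$ is stable under all $E_k$, and $E_jV'=0$. If $V'\neq\mathbb Cv_n$, take a weight vector in $V'$ whose depth has least positive height. Some $E_k$ maps it to a nonzero multiple of $v_n$, and necessarily $k=j$. This is a contradiction.

So the projection onto $\mathbb Cv_n$ lies in $\mathcal E$, and hence so does the vector $v_n\otimes\bar v_n$. By [L, §23.3], this weight zero vector generates $V_n\otimes\bar V_n$, subject only to being killed by $E_k^{m_k+1}$ and $F_k^{m_k+1}$, where $m_k=(n\omega,\alpha_k^\vee)$. Any given $L_j$-invariant vector is therefore its image under a morphism of $\mathcal C$, for $n$ large. By Frobenius reciprocity, $\mathcal C_j\subset\mathcal E$. ∎

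The results of this section combine into the main theorem.

**Theorem 4.6.** *Let $G$ be a compact connected simple Lie group of rank at least two, and let $0<q<1$. Every unitary tensor functor from $\operatorname{Rep}G_q$ to a C\*-tensor category with simple unit is of exactly one of the types* (I), (II), (III).

*Proof.* By Theorem 4.4 and Proposition 4.5, one of the types occurs. Types (I) and (II) exclude each other, and both preserve dimensions. In type (III), the projection onto $\mathbb Cv\subset V_1$ belongs to $\mathcal D$ for some $j$. Its two traces $q^{\mp2(\rho,\omega)}$ differ, so dimensions are not preserved. ∎

## 5. Examples

### 5.1. Bundles Over a Base With Trivial Centre

Let $\mathcal V$ be a unital C\*-algebra with trivial centre. Let $P$ be a quantum principal $G_q$-bundle over it, whose algebra $\mathcal B$ is the algebraic core of a free action on a C\*-algebra. The associated bimodules $\mathcal E_u$ of [D] are then Hilbert bimodules. After replacing $u$ by $\bar u$ they form a unitary tensor functor, and every such functor comes from a bundle [N]. So exactly one of the following holds.

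1. The bimodules $\mathcal E_u$, for irreducible $u$, are irreducible and mutually inequivalent. Equivalently, $\mathcal V'\cap\mathcal B=\mathbb C$.
2. Each $\mathcal E_u$ has dimension $d(u)$, and all of them are direct sums of members of one finite list of bimodules.
3. The structure group of $P$ reduces to a proper Levi subgroup.

A single associated bundle can decide the matter.

**Corollary 5.1.** *Let $\tau$ be as in Theorem 4.6. If $\tau(U)$ is irreducible for one nontrivial irreducible $U$, then $\tau$ is of type* (I) *or* (II). *Type* (II) *can occur only if $q$ is an algebraic unit.*

*Proof.* The restriction of $U$ to $L_j$ is reducible, since $T_j$ is central in $L_j$ and does not act on $U$ by scalars. This excludes (III).

In type (II), $d(U)$ is an eigenvalue of a finite integer matrix. It is also a symmetric integer Laurent polynomial in $q$, of the form $q^{-k}+\dots+q^k$ with $k>0$. So $q$ and $q^{-1}$ are algebraic integers. ∎

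### 5.2. Standard Invariants of Subfactors

A nontrivial irreducible $U\in\mathcal C$ defines a subfactor planar algebra $\mathcal P_U$, with box spaces $\operatorname{End}(U\otimes\bar U\otimes U\otimes\cdots)$.

**Corollary 5.2.** *A spherical subfactor planar algebra which properly contains $\mathcal P_U$ has finite depth. If $q$ is not an algebraic unit, there is no such planar algebra.*

*Proof.* The even part of $\mathcal P_U$ is the representation category of the deformed adjoint group. The inclusion defines a dimension-preserving unitary tensor functor on it. If this functor is full, the box spaces agree by Frobenius reciprocity. Now apply Theorem 4.4 and Corollary 5.1. ∎

### 5.3. Bundles Over a Point and Quantum Groups of Kac Type

A bundle over a point corresponds to a unitary fibre functor on $\mathcal C$. It defines a compact quantum group $H$ monoidally equivalent to $G_q$, and $H$ is of Kac type exactly when the functor preserves dimensions. An example is the quantum automorphism group of the Higman–Sims graph, for which $G=SO(5)$; see [K, RV]. In particular, type (II) does occur.

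**Theorem 5.3.** *Let $H$ be a compact quantum group of Kac type which is monoidally equivalent to $G_q$.*

(a) *Every proper closed quantum subgroup of $H$ is finite.*

(b) *Assume that $G$ has trivial centre. Let $\pi$ be a unital \*-homomorphism from $\mathcal O(H)$ onto a weakly dense subalgebra of a finite factor $(Q,\operatorname{tr})$. Then either $Q$ is a matrix algebra, or $\operatorname{tr}\circ\pi$ is the Haar state. In the second case $\pi$ extends to an isomorphism $L^\infty(H)\cong Q$.*

*Proof.* (a) A closed quantum subgroup is again of Kac type, so restriction to it preserves dimensions. Each of its irreducible representations occurs in a restricted one. Now apply Theorem 4.4.

(b) Let $\tilde U$ be the space of the representation of $H$ corresponding to $U\in\mathcal C$. Let $w_U\in Q\otimes B(\tilde U)$ be the image of that representation under $\pi$. Put $\mathcal L=L^2(Q)$, and define an extension by
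$$\mathcal M(U,U')=B(\mathcal L\otimes\tilde U,\mathcal L\otimes\tilde U'),\qquad1_V\otimes X=(w_V)_{12}X_{13}(w_V)_{12}^*,$$
with the ordinary tensoring on the right. Let $\mathcal M_0(U,U')=Q\otimes B(\tilde U,\tilde U')$, and let $\varphi$ be the vector state of $1\in L^2(Q)$.

Since $H$ is of Kac type and $(w_{\bar U})_{12}(w_U)_{13}$ fixes $R_U$, we have
$$\operatorname{Tr}^rX=(\mathrm{id}\otimes\operatorname{Tr})(X),\qquad\operatorname{Tr}^\ell X=(\mathrm{id}\otimes\operatorname{Tr})(w_U^*Xw_U). \tag{5.1}$$
So Lemma 2.1 applies and gives a boundary map $\Psi$.

The adjoint action is a \*-representation of $\mathcal O(H)$, both on $L^2(Q)$ and on the Hilbert–Schmidt operators on $\mathcal L$. The character of $U$ acts by
$$\Theta(U)y=(\mathrm{id}\otimes\operatorname{Tr})\bigl(w_U(y\otimes1)w_U^*\bigr).$$
These representations of the fusion algebra are admissible [PV, §6]. By the equality case of the Cauchy–Schwarz inequality, their invariant vectors commute with $Q$.

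Suppose that $\Psi(\mathcal M)\subset\mathcal C$. By (2.1) and (5.1), the restriction of $\Psi$ to $B(\mathcal L)$ is a state whose centralizer contains the coefficients of every $w_U$. Connes' argument [BO, §6.2] then gives unit Hilbert–Schmidt operators which asymptotically commute with these coefficients. By property (T), some nonzero Hilbert–Schmidt operator commutes with $Q$. Hence $Q$ is a matrix algebra.

Suppose that $\Psi(\mathcal M)\not\subset\mathcal C$. Here $\mathcal H^G=L^2(Q)$. For $y,y'\in Q$ we have
$$\langle a\,y[1],y'[1]\rangle=\bigl\langle\Psi\bigl((1_{V_1}\otimes y')^*(y\otimes1_{V_1})\bigr)v,v\bigr\rangle=d(V_1)^{-1}\langle y,\Theta(V_1)y'\rangle .$$
The object $V_1\otimes\bar V_1$ generates $\mathcal C$, because $G$ has trivial centre. As $Q$ is a factor, property (T) shows that the compression of $a$ to $\mathcal H^G\ominus\mathbb C\Omega$ has norm less than $1$. Lemma 4.1 now gives $\mathcal H\cap\mathcal K^j=\mathbb C\Omega$ for every $j$.

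Let $S$ be nontrivial and irreducible, and let $s_1,s_2\in\tilde S$. The morphisms $x_1=1\otimes s_1^*$ and $x_2=(1\otimes s_2^*)w_S^*$ satisfy (4.1), by the definition of the two tensorings. Proposition 4.3 gives $\Psi(x_1^*x_2)=0$. Taking the trace, we get
$$(\operatorname{tr}\otimes\operatorname{Tr})\bigl((1\otimes s_1s_2^*)w_S^*\bigr)=0 .$$
So $\operatorname{tr}\circ\pi$ vanishes on the coefficients of all nontrivial irreducible representations. It is therefore the Haar state. ∎

## References

[A1] Y. Arano, *Unitary spherical representations of Drinfeld doubles*, J. reine angew. Math. 742 (2018).

[A2] Y. Arano, *Comparison of unitary duals of Drinfeld doubles and complex semisimple Lie groups*, Comm. Math. Phys. 351 (2017).

[ALW] Y. Arano, T. de Laat, J. Wahl, *Howe–Moore type theorems for quantum groups and rigid C\*-tensor categories*, Compos. Math. 154 (2018).

[BH] R. Boutonnet, C. Houdayer, *Stationary characters on lattices of semisimple Lie groups*, Publ. Math. IHÉS 133 (2021).

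[BCV] M. Brannan, E. Culf, M. Vernooij, *Quantum expanders and property (T) discrete quantum groups*, arXiv:2502.01974.

[BO] N. Brown, N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations*, AMS, 2008.

[D] M. Đurđević, *Quantum principal bundles and Tannaka–Krein duality theory*, Rep. Math. Phys. 38 (1996).

[HY] L. Hataishi, M. Yamashita, *Injectivity for algebras and categories with quantum symmetry*, preprint, 2022.

[K] G. Kuperberg, *Jaeger's Higman–Sims state model and the $B_2$ spider*, J. Algebra 195 (1997).

[L] G. Lusztig, *Introduction to Quantum Groups*, Birkhäuser, 1993.

[M] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[N] S. Neshveyev, *Duality theory for nonergodic actions*, Münster J. Math. 7 (2014).

[NT] S. Neshveyev, L. Tuset, *Compact Quantum Groups and Their Representation Categories*, SMF, 2013.

[NY1] S. Neshveyev, M. Yamashita, *Poisson boundaries of monoidal categories*, Ann. Sci. Éc. Norm. Supér. 50 (2017).

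[NY2] S. Neshveyev, M. Yamashita, *Classification of non-Kac compact quantum groups of SU(n) type*, Int. Math. Res. Not. (2016).

[NZ] A. Nevo, R. Zimmer, *A structure theorem for actions of semisimple Lie groups*, Ann. of Math. 156 (2002).

[P] J. Peterson, *Character rigidity for lattices in higher-rank groups*, preprint, 2014.

[PV] S. Popa, S. Vaes, *Representation theory for subfactors, λ-lattices and C\*-tensor categories*, Comm. Math. Phys. 340 (2015).

[RV] L. Rollier, S. Vaes, *Quantum automorphism groups of connected locally finite graphs and quantizations of discrete groups*, arXiv:2209.03770.
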